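\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\F{\mathcal{F}}
\def\NN{\mathcal{N}}
\def\D{\mathcal{D}}
\def\Q{\mathcal{Q}}
\def\E{\mathcal{E}}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}
\def\dev{\mathsf{dev}}
\def\en{\mathsf{end}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On foliations admitting a transverse conformal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the foliated Ferrand--Obata conjecture: a smooth transversely conformal foliation of codimension at least three on a compact connected manifold is Riemannian or transversely M\"obius. When it is not Riemannian, its developing map omits at most one point of the sphere. The same holds for transverse strictly pseudoconvex CR structures, and for all regular parabolic geometries of rank one. We also show that the Riemannian case can be detected along a single leaf, and we deduce a splitting theorem for conformal product structures.
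\end{abstract}

\tableofcontents

\section{Introduction}

A structure preserved by the holonomy pseudo-group of a foliation restricts the way in which the leaves can approach each other. If the structure is a Riemannian metric, the leaves are locally equidistant, and Molino's theory \cite{Mol} describes them. If it is only a conformal class, the holonomy may contract, and one would like to know which conformal classes allow this. For groups the answer is the theorem of Ferrand and Obata \cite{Fer,Oba}: the conformal group of a connected Riemannian manifold preserves a metric in the conformal class, unless the manifold is conformal to the round sphere or to the Euclidean space. Schoen \cite{Sch} proved the CR analogue, and Frances \cite{Fra} treated all regular parabolic geometries of rank one.

The \emph{foliated Ferrand--Obata conjecture} asserts that a transversely conformal foliation of codimension $q\ge3$ on a compact connected manifold is Riemannian or transversely M\"obius. Following his work with Frances \cite{FT}, Tarquini \cite{Tar} proved it for transversely analytic foliations. In the smooth category, Kourganoff \cite{Kou} proved it for transverse similarity structures. Flamencourt and Zeghib \cite[Theorem 2.13]{FZ} gave a new proof of this case, by linearizing the holonomy. Their statement also contains a stability property: equicontinuity on one closed invariant subset makes the foliation Riemannian.

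The general dichotomy is stated by Zhukova in \cite{Zhu11}, and her approach is carried over to rank one geometries in the note \cite{Zhu13}. The leading assertion of \cite{Zhu11} is that every non-Riemannian conformal foliation of codimension at least three, on a manifold which need not be compact, has a minimal set which is an attractor. Section~\ref{SectCounter} gives a counter-example to that assertion. The dichotomy is recorded as an open conjecture in \cite[\S1.3]{Kou} and, in October 2026, in \cite[Conjecture 2.11]{Jia}. Our arguments use nothing from \cite{Zhu11,Zhu13}.

We prove the conjecture, together with the stability property, for all regular parabolic geometries of rank one. We also recover the global part of the Ferrand--Obata theorem: a non-Riemannian foliation develops onto the whole sphere or onto the sphere minus a point. This was obtained for complete conformal foliations in \cite{Zhu12}; no completeness is assumed here.

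We keep the scheme of \cite{Kou,FZ}. The curvature defines an invariant singular metric, and one shows that the equicontinuity domain contains the set where this metric is non-zero, and is open and closed. The new difficulty is that conformal holonomy is not linear. A conformal map can have a ``pole'' very close to a point where its derivative is moderate, so derivatives along a leaf do not control the domains of the holonomy maps. We encode the position and the size of this pole by a point of the hyperbolic space, which we call a viewpoint. A path in a leaf then gives a path of viewpoints, and we stop it when it first leaves a suitable half-space. The other side of the half-space is free of poles, and there we find a ball of definite size which the holonomy contracts strongly. This is in the spirit of Zalcman's rescaling lemma \cite{Zal}. The control of curves through their developments is borrowed from \cite{Fra}.

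Section~\ref{SectPre} contains the statements. Viewpoints are constructed in Section~\ref{SectView}, and the equicontinuity domain is introduced in Section~\ref{SectEqui}. The half-space argument occupies Section~\ref{SectHalf}. The theorems on foliations are proved in Section~\ref{SectProofs}, and Section~\ref{SectProd} applies them to a conjecture of Jiang on Weyl connections with reducible holonomy.

\section{Definitions and results}\label{SectPre}

Except in Section~\ref{SectCounter}, $M$ is a compact connected manifold without boundary, and $\tilde M$ is its universal cover. It carries a smooth foliation $\F$ of codimension $q\geq 1$, with normal bundle $\NN=TM/T\F$. A path $c$ contained in a leaf is called \emph{leafwise}, and $h_c:\NN_{c(0)}\to\NN_{c(1)}$ denotes its infinitesimal holonomy. The foliation is \emph{Riemannian} if all the $h_c$ preserve a smooth metric on $\NN$. The infinitesimal holonomy is \emph{bounded along a leaf} if $\sup\|h_c\|<\infty$, the supremum being taken over all paths in that leaf. Since paths can be reversed, this is a two-sided bound.

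\subsection{Foliations with a transverse conformal structure}
Let a Lie group $G$ act faithfully and transitively on a connected manifold $X$. One says that $\F$ is \emph{transversely modelled on $(G,X)$} if it is defined by local submersions to $X$ which differ by elements of $G$. These assemble into a developing map $\dev:\tilde M\to X$, equivariant under a homomorphism $\pi_1(M)\to G$. \emph{Transversely M\"obius} means transversely modelled on $(\mathsf{Conf}(S^q),S^q)$.

\begin{theorem}\label{ThmConf}
Assume that $q\ge3$ and that $\F$ has a smooth holonomy-invariant transverse conformal structure. Then either the conformal class contains a smooth holonomy-invariant metric, or $\F$ is transversely M\"obius and its developing map omits at most one point of $S^q$.
\end{theorem}

\subsection{Foliations with a transverse parabolic geometry of rank one}
Let $\HH$ be a real, complex, quaternionic or octonionic hyperbolic space, with boundary sphere $X$. Let $G$ be a group of isometries of $\HH$ containing the identity component of the isometry group, and $P$ the stabilizer of a point $o\in X$. The Lie algebra of $G$ has a grading $\g=\g_{-2}\oplus\dots\oplus\g_2$, with $\g_{\pm2}=[\g_{\pm1},\g_{\pm1}]$, which is zero in the real case. Writing $\g^i=\bigoplus_{j\ge i}\g_j$, the Lie algebra of $P$ is $\p=\g^0$.

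\begin{definition}
A \emph{transverse parabolic geometry of rank one} on $\F$ is given by local submersions defining $\F$, with values in a manifold endowed with a regular Cartan geometry of type $(G,P)$, whose transition maps lift to a cocycle of isomorphisms of Cartan geometries. \emph{Regular} means that the curvature satisfies $\kappa(\g^i,\g^j)\subset\g^{i+j+1}$.
\end{definition}

Conformal structures in dimension at least three, strictly pseudoconvex CR structures of hypersurface type, and quaternionic and octonionic contact structures determine such Cartan geometries in a functorial way; see \cite[Theorem 3.1.14 and Chapter 4]{CS} and \cite{Fra}. In the real case regularity is automatic.

Pulling back by the submersions gives a principal $P$-bundle $\pi:B\to M$, whose points are called \emph{frames}, and a $\g$-valued one-form $\omega$ on $B$. The kernel of $\omega$ is tangent to the \emph{lifted foliation} $\hat\F$. This foliation is $P$-invariant, and its leaves cover those of $\F$. In the conformal case, frames are $2$-jets of transverse charts.

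\begin{theorem}\label{ThmMain}
Let $\F$ have a transverse parabolic geometry of rank one. If $\F$ is not Riemannian, then the curvature vanishes identically, so that $\F$ is transversely modelled on $(G,X)$, and the developing map omits at most one point of $X$.
\end{theorem}

\begin{theorem}\label{ThmStab}
Let $\F$ have a transverse parabolic geometry of rank one. Each of the following conditions implies that $\F$ is Riemannian:
\begin{enumerate}
\item one leaf of $\hat\F$ is relatively compact in $B$;
\item for some $k\ge1$, the bundle $(\NN^*)^{\otimes k}$ has a continuous holonomy-invariant section which is not identically zero;
\item the infinitesimal holonomy is bounded along one non-compact leaf.
\end{enumerate}
\end{theorem}

For instance, (2) holds if $\F$ has a non-constant $C^1$ first integral, or a non-zero basic form of positive degree.

\begin{remark}
These statements are sharp in the following respects.

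(a) The suspension of a non-trivial translation of $S^q=\R^q\cup\{\infty\}$ is not Riemannian, although it has a compact leaf with trivial infinitesimal holonomy. So ``non-compact'' cannot be removed from (3). Here $\dev$ is onto.

(b) The lines parallel to an axis induce a non-Riemannian foliation on the Hopf manifold $(\R^{q+1}\setminus\{0\})/(x\sim2x)$. Here $\dev$ omits one point. The space of leaves of $\tilde M$ is not Hausdorff, which is why one cannot simply apply the classical Ferrand--Obata theorem to it.

(c) As is well known, Theorem~\ref{ThmConf} fails for $q\le2$. The Reeb foliation of $S^3$, and the transversely holomorphic flow induced on $S^3$ by $z\partial_z+\tau w\partial_w$ with $\tau\notin\R$, are not Riemannian. They are not M\"obius either, since a developing map defined on $S^3$ would be a fibration.

We do not decide whether a non-Riemannian conformal foliation of a compact manifold always has an attractor.
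\end{remark}

\subsection{Weyl connections and conformal products}
A \emph{Weyl connection} is a torsion-free connection preserving a conformal class. A transverse similarity structure gives a holonomy-invariant transverse Weyl connection which is locally metric. The next statement, valid in every codimension, therefore extends the theorem of Kourganoff and Flamencourt--Zeghib.

\begin{corollary}\label{CorWeyl}
Let $\F$ have a holonomy-invariant transverse conformal class and a holonomy-invariant transverse Weyl connection for it. If the infinitesimal holonomy is bounded along one leaf, then $\F$ is Riemannian. If $\F$ is not Riemannian, then the connection is flat and the developing map $\tilde M\to\R^q$ is onto.
\end{corollary}

A \emph{conformal product structure} on $M$ consists of a conformal class, a Weyl connection $D$, and an orthogonal $D$-parallel splitting $TM=T_1\oplus T_2$ with non-zero summands. It is \emph{global on $\tilde M$} if $\tilde M$ is diffeomorphic to a product whose factors are tangent to the lifts of $T_1$ and $T_2$.

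\begin{theorem}\label{ThmProd}
Consider a conformal product structure on $M$ with $\operatorname{rank}T_2\ge3$. Either it is global on $\tilde M$, or the foliation tangent to $T_1$ is transversely M\"obius and its developing map omits at most one point. The structure is global on $\tilde M$ whenever $\pi_1(M)$ has Kazhdan's property (T), and in particular when $\pi_1(M)$ is finite.
\end{theorem}

The simply connected case is \cite[Conjecture 2.12]{Jia}. Jiang proved it for analytic structures, and observed that it would follow from the smooth dichotomy.

\section{Construction of the viewpoints}\label{SectView}

From here on, $\F$ has a transverse parabolic geometry of rank one.

\subsection{The model}
Fix $O\in\HH$, and let $o'$ be the other end of the geodesic through $O$ and $o$. We take the grading adapted to this geodesic. Then $P=NAK_0$, where $K_0$ is the compact stabilizer of $O$ in $P$, $N=\exp(\g_1\oplus\g_2)$, and $A=\{\delta_t\}_{t>0}$ acts on $\g_i$ by $t^i$. We identify $N$ with $X\setminus\{o\}$ by $w\mapsto w\cdot o'$, so that $\delta_t$ is the dilation of ratio $t$. Every point of $\HH$ is uniquely written $w\delta_t\cdot O$. We denote it by $(w,t)$ and call $t$ its \emph{height}. In the real case this is the upper half-space model, with $N=\R^q$ and $o=\infty$.

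Choose a Riemannian metric $|\cdot|_O$ on $X$ invariant under the stabilizer of $O$. Transporting it by $G$ gives a \emph{visual metric} $|\cdot|_y$ for each $y\in\HH$. Lengths measured with it are called \emph{$y$-lengths}.

Let $\D\subset TX$ be the $G$-invariant distribution with $\D_o=\g^{-1}/\p$. Curves tangent to $\D$ are called \emph{admissible}; in the real case all curves are. The group $G$ acts conformally on $\D$, and
\begin{equation}\label{height}
|v|_{(w,t)}=t\,|v|_O\qquad(v\in\D_o).
\end{equation}
On $N$, the distribution $\D$ is left-invariant and generated by $\g_1$. Let $|\cdot|_N$ be the left-invariant norm on $\D$ equal to $|\cdot|_O$ at the identity, and $d_N$ the associated Carnot distance. For $\xi\in N$, define $\lambda_y(\xi)>0$ by $|\cdot|_y=\lambda_y(\xi)|\cdot|_N$ on $\D_\xi$. We gather some classical facts.

\begin{lemma}\label{LemModel}
There is $C_1\ge1$ such that the following hold.
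\begin{enumerate}
\item If $d(y,y')\le1$, then $|\cdot|_y\le C_1|\cdot|_{y'}$.
\item For $y=(w,t)$ and $\xi\in N$,
\[
C_1^{-1}\frac{t}{t^2+d_N(w,\xi)^2}\le\lambda_y(\xi)\le C_1\frac{t}{t^2+d_N(w,\xi)^2}.
\]
\item If $y_n\to\xi\in X$, the $y_n$-diameter of any compact subset of $X\setminus\{\xi\}$ tends to $0$.
\item There is a bijection $v\mapsto e$ from $\g_{-1}\setminus\{0\}$ to $\g_1\setminus\{0\}$, homogeneous of degree $-1$, such that $\exp(sv)\cdot o=\exp(e/s)\in N$ for $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from homogeneity and compactness. In (2), the action of $NA$ reduces us to $y=O$. Let $j\in G$ fix $O$ and exchange $o$ and $o'$. Since $j\delta_t=\delta_{1/t}j$, the conformal factor $J$ of $j$ for $|\cdot|_N$ is homogeneous of degree $-2$ on $N\setminus\{1\}$. Moreover $\lambda_O(\xi)=\lambda_O(j\xi)J(\xi)$, and $j\xi$ stays in a compact subset of $N$ when $d_N(1,\xi)\ge1$. This gives (2). For (3), write $y_n=k_n\delta_{t_n}\cdot O$ with $k_n$ fixing $O$, $k_no\to\xi$ and $t_n\to\infty$; the maps $\delta_{t_n}^{-1}$ shrink compact subsets of $N$ to a point. For (4), let $e$ be the multiple of the image of $v$ under the Cartan involution for which $(e,[e,v],v)$ is an $\mathfrak{sl}_2$-triple, and compute in the projective line.
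\end{proof}

\subsection{Viewpoints}
The bundle $B\times_P\HH\to M$ has contractible fibres, hence a section. So we may fix a smooth map
\[
\rho:B\to\HH,\qquad\rho(bp)=p^{-1}\rho(b)\quad(p\in P).
\]
We call $\rho(b)$ the \emph{viewpoint} of $b$. As $M$ is compact, $\rho$ is proper, and $B_0=\rho^{-1}(O)$ is a compact principal $K_0$-bundle over $M$.

Through $\omega$, a frame $b$ identifies $\NN_{\pi(b)}$ with $\g/\p=T_oX$. The norm $|\cdot|_{\rho(b)}$ and the subspace $\D_o$ then define a metric on $\NN$ and a subbundle of $\NN$, which do not depend on $b$. Fix a complement $\Q$ of $T\F$ in $TM$, and a Riemannian metric on $M$ which induces the above metric on $\Q\simeq\NN$. A curve of $M$ is \emph{admissible} if it is tangent to the subbundle of $\Q$ corresponding to $\D_o$.

Let $c$ be a leafwise path and $\hat c$ a lift of $c$ to a leaf of $\hat\F$. In the frames $\hat c(0)$ and $\hat c(1)$, the map $h_c$ is the identity. By \eqref{height}, its restriction to $\D_o$ is a similarity of ratio
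\begin{equation}\label{ratio}
r(c)=\frac{\text{height of }\rho(\hat c(1))}{\text{height of }\rho(\hat c(0))}.
\end{equation}

\subsection{Short curves}
All curves are piecewise smooth. Let $\sigma$ be a curve in $M$, and $\beta$ a lift of $\sigma$ starting at a frame $b$. Solve $g^{-1}g'=\omega(\beta')$ in $G$ with $g(0)=1$, and set
\[
\alpha(s)=g(s)\cdot o,\qquad y(s)=g(s)\cdot\rho(\beta(s)).
\]
Replacing $\beta(s)$ by $\beta(s)p(s)$, with $p(0)=1$, replaces $g$ by $gp$. So $\alpha$ and $y$ only depend on $\sigma$ and $b$. The curve $\alpha$ is the \emph{development} of $\sigma$. There is a constant $C_2\geq 1$ such that, for $\sigma$ tangent to $\Q$,
\begin{equation}\label{speed}
|\alpha'(s)|_{y(s)}=|\sigma'(s)|,\qquad|y'(s)|\le C_2|\sigma'(s)|.
\end{equation}
The equality is the definition of the metric. For the inequality we may take $\beta$ in $B_0$, because changing $b$ only translates $y$. Then $g^{-1}y'=\omega(\beta')\cdot O$ depends linearly on $\sigma'$, the vectors tangent to the fibres of $B_0$ contributing nothing, and $B_0$ is compact.

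Conversely, for $a\in\g$ let $Z_a$ be the vector field on $B$ defined by $\omega(Z_a)=a$ and $\pi_*Z_a\in\Q$. It projects to a vector field on the Cartan bundle of each local quotient, so its local flow preserves $\hat\F$. Given a curve $\alpha:[0,1]\to X$ starting at $o$, choose a lift $g$ to $G$ with $g(0)=1$. Let $\Phi_g(b)$ be the value at time $1$, if it exists, of the solution of
\[
\beta'=Z_{g^{-1}g'}(\beta),\qquad\beta(0)=b.
\]
The map $\Phi_g$ is a diffeomorphism between open subsets of $B$ which preserves $\hat\F$. The curve $\pi\circ\beta$ is the unique curve tangent to $\Q$ with development $\alpha$ from $b$. Its endpoint does not depend on $g$, and we denote it by $\en(b,\alpha)$.

Put $\epsilon=1/(2C_1C_2)$. We say that $\alpha$ is \emph{short from $y$} if its $y$-length is at most $\epsilon$.

\begin{lemma}\label{LemShort}
If $\alpha$ is short from $\rho(b)$, then $\Phi_g(b)$ is defined, and
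\[
d\big(g(1)\rho(\Phi_g(b)),\rho(b)\big)\le1.
\]
The length of $\pi\circ\beta$ is at most $C_1$ times the $\rho(b)$-length of $\alpha$.
\end{lemma}

\begin{proof}
As long as $d(y(s),\rho(b))\le1$, equation \eqref{speed} gives $|\sigma'|\le C_1|\alpha'|_{\rho(b)}$ and $|y'|\le C_1C_2|\alpha'|_{\rho(b)}$, where $\sigma=\pi\circ\beta$. So $y(s)$ stays within distance $1/2$ of $\rho(b)$. Then $\rho(\beta(s))=g(s)^{-1}y(s)$ stays bounded. Since $\rho$ is proper, the solution exists up to time $1$.
\end{proof}

\begin{lemma}[Sliding]\label{LemSlide}
Let $\hat c$ be a path in a leaf of $\hat\F$, and $y_s=\rho(\hat c(s))$. Let $\alpha$ be a curve from $o$ to $\xi\in N$ which is short from every $y_s$. Then $c^\alpha(s)=\en(\hat c(s),\alpha)$ is a leafwise path, and
\[
C_1^{-2}\frac{\lambda_{y_1}(\xi)}{\lambda_{y_0}(\xi)}\le r(c^\alpha)\le C_1^{2}\frac{\lambda_{y_1}(\xi)}{\lambda_{y_0}(\xi)}.
\]
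\end{lemma}

\begin{proof}
The map $\Phi_g$ is defined along $\hat c$, so $b_s=\Phi_g(\hat c(s))$ is a path in a leaf of $\hat\F$. For $v\in\D_o\setminus\{0\}$ we have $r(c^\alpha)=|v|_{\rho(b_1)}/|v|_{\rho(b_0)}$. Translating by $g(1)$, this equals $\lambda_{z_1}(\xi)/\lambda_{z_0}(\xi)$, where $z_s=g(1)\rho(b_s)$. Finally $d(z_s,y_s)\le1$ by Lemma~\ref{LemShort}.
\end{proof}

\section{Equicontinuity domain}\label{SectEqui}

Let $\E\subset M$ be the set of points $x$ such that the leaf of $\hat\F$ through one, hence any, frame over $x$ is relatively compact. Equivalently, the viewpoints of this leaf form a bounded subset of $\HH$. A point $x\in M$ is \emph{contracted} if $\inf r(c)=0$, the infimum being taken over the leafwise paths starting at $x$. Both $\E$ and the set of contracted points are saturated. They are disjoint, by \eqref{ratio}.

Fix a norm on $\g$, and let $\varphi_a$ be the time-one map of $Z_a$.

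\begin{proposition}\label{PropOpen}
\begin{enumerate}
\item Let $S\subset B$ be saturated and relatively compact. There is $\eta>0$ such that, for $|a|\le\eta$, the map $\varphi_a$ is defined on $S$ and sends each leaf of $S$ onto a leaf, all these images lying in a fixed compact set.
\item The set $\E$ is open, and every compact subset of $\pi^{-1}(\E)$ has a relatively compact saturation.
\item Let $\beta:[s_1,s_2]\to\pi^{-1}(\E)$ be an integral curve of $Z_v$, and let $b'$ lie in the leaf of $\beta(s_1)$. Then the integral curve of $Z_v$ passing through $b'$ at time $s_1$ is defined on $[s_1,s_2]$, and at each time $s$ it lies in the leaf of $\beta(s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $K$ be a compact neighbourhood of $\bar S$. Choose $\eta$ so that, for $|a|\le\eta$, the map $\varphi_a$ is defined near $K$ and sends $\bar S$ into $K$. If $\hat L\subset S$ is a leaf, $\varphi_a(\hat L)$ is an open subset of a leaf $\hat L'$. Let $b'$ be in its closure for the topology of $\hat L'$. Then $b'\in K$, so $\varphi_{-a}$ sends a small plaque around $b'$ into a single leaf, which must be $\hat L$. Thus $\varphi_a(\hat L)$ is also closed in $\hat L'$, and equals $\hat L'$.

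(2) Apply (1) to the leaf of a frame $b\in\pi^{-1}(\E)$. The points $\varphi_a(b)$, for $a$ small, form a transversal of $\hat\F$. So $b$ has a neighbourhood with relatively compact saturation, and both assertions follow.

(3) Apply (1) to the saturation of $\beta([s_1,s_2])$, and advance by time steps $\Delta s$ with $|v|\Delta s\le\eta$.
\end{proof}

\section{Contraction of the holonomy}\label{SectHalf}

\subsection{Half-spaces}
Fix a unit vector $e\in\g_1$. Let $\ell:N\to\R$ be the homomorphism $\ell(\exp(a_1+a_2))=\langle a_1,e\rangle$, where $a_i\in\g_i$. It is $1$-Lipschitz for $d_N$. For $\xi\in N$, let $\alpha_\xi$ be the half-line $\{\xi\exp(ue):u\ge0\}\cup\{o\}$, travelled from $o$ to $\xi$. It is a smooth admissible arc, by Lemma~\ref{LemModel}(4). Set
\[
m=4C_1/\epsilon,\qquad F(w,t)=\ell(w)+mt.
\]
The next lemma says that a viewpoint in $\{F\le R\}$ has no pole in $\{\ell\ge R\}$.

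\begin{lemma}\label{LemHalf}
Let $y=(w,t)$ satisfy $F(y)\le R$, and let $\tau\ge0$. If $\ell(\xi)\ge R+\tau$, then
\[
\lambda_y(\xi)\le\frac{C_1t}{(\tau+mt)^2},\qquad y\text{-length}(\alpha_\xi)\le\frac{C_1t}{\tau+mt}\le\frac\epsilon4.
\]
An admissible curve in $\{\ell\ge R+\tau\}$ whose length for $|\cdot|_N$ is at most $\tau$ has $y$-length at most $\epsilon/4$.
\end{lemma}

\begin{proof}
We have $d_N(w,\xi)\ge\ell(\xi)-\ell(w)\ge\tau+mt$, so the first bound follows from Lemma~\ref{LemModel}(2). The second is obtained by integration, since $\ell(\xi\exp(ue))=\ell(\xi)+u$. The last one follows from $C_1\tau t/(\tau+mt)^2\le C_1/m$.
\end{proof}

Let $b$ be a frame with leaf $\hat L$, and suppose that $F$ is not bounded above on $\rho(\hat L)$. For each large integer $n$, choose a path $\hat c_n:[0,1]\to\hat L$ starting at $b$ and stopped at the first time when $F\circ\rho$ takes the value $n$. Let $y_n=(w_n,t_n)$ be its last viewpoint, so that $\ell(w_n)+mt_n=n$. We call $(\hat c_n,y_n)$ an \emph{exit sequence} for $b$.

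\begin{proposition}\label{PropKey}
Let $(\hat c_n,y_n)$ be an exit sequence for $b$. Let $\xi_n\in N$ satisfy, for some constant $k$,
\[
\ell(\xi_n)=n+2t_n,\qquad d_N(w_n,\xi_n)\le kt_n.
\]
Then the points $x_n=\en(b,\alpha_{\xi_n})$ converge to $\pi(b)$, and infinitely many of them are contracted.
\end{proposition}

\begin{proof}
Write $\rho(b)=y_0=(w_0,t_0)$, and take $n$ so large that $F(y_0)\le n/2$. By Lemma~\ref{LemHalf}, the curve $\alpha_{\xi_n}$ has length at most $\epsilon/4$ from every viewpoint of $\hat c_n$. By the same lemma with $R=\tau=n/2$, its $y_0$-length is $O(1/n)$. Hence $x_n\to\pi(b)$, by Lemma~\ref{LemShort}. Let $g_n$ be a lift of $\alpha_{\xi_n}$, and set
\[
b_n=\Phi_{g_n}(\hat c_n(1)),\qquad x_n'=\pi(b_n).
\]
By Lemma~\ref{LemSlide}, the points $x_n$ and $x'_n$ lie in the same leaf. We claim that there are $\delta>0$ and $C>0$, independent of $n$, such that
\begin{equation}\label{claim}
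\text{every point of }B(x_n',\delta)\text{ is the origin of a leafwise path with }r\le C/n.
\end{equation}

Let $W_n$ be the closed $d_N$-ball of centre $\xi_n$ and radius $t_n$. It lies in $\{\ell\ge n+t_n\}$. Put $k'=C_1(1+(k+1)^2)$. By Lemmas~\ref{LemModel}(2) and~\ref{LemHalf}, on $W_n$ we have
\begin{equation}\label{twobounds}
\lambda_{y_n}\ge\frac1{k't_n},\qquad\lambda_{y_0}\le\frac{C_1t_0}{(n/2+t_n)^2}\le\frac{C_1t_0}{2nt_n}.
\end{equation}
Fix $\delta_1>0$ with $C_2\delta_1\le1$ and $C_1^2k'\delta_1<1$. Let $\sigma$ be an admissible curve of $M$ starting at $x_n'$, of length at most $\delta_1$. Develop it from $b_n$ and translate the result by $g_n(1)$. This gives an admissible curve $\alpha^+$ in $X$ starting at $\xi_n$, and a curve $y(s)$ in $\HH$. The latter starts within distance $1$ of $y_n$ by Lemma~\ref{LemShort}, and has length at most $1$ by \eqref{speed}. Hence the $y_n$-length of $\alpha^+$ is at most $C_1^2\delta_1<1/k'$. By the first bound in \eqref{twobounds}, $\alpha^+$ cannot leave $W_n$, and its length for $|\cdot|_N$ is at most $t_n$.

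By Lemma~\ref{LemHalf}, the concatenation $\alpha$ of $\alpha_{\xi_n}$ and $\alpha^+$ is therefore short from every viewpoint of $\hat c_n$. Moreover, $\en(\hat c_n(1),\alpha)$ is the endpoint of $\sigma$. Apply Lemma~\ref{LemSlide} and reverse the path that it gives. By \eqref{twobounds}, the endpoint of $\sigma$ is the origin of a leafwise path with
\[
r\le C_1^3k't_0/(2n).
\]

By regularity, the distribution defined by $\D_o$ on a local quotient of $\F$ is bracket generating. By the Chow--Rashevskii theorem, nearby points of this quotient are joined by arbitrarily short curves tangent to it, and these curves lift to $\Q$. Covering $M$ by finitely many foliated charts, we obtain $\delta>0$ with the following property. If $d(x,x')<\delta$, some admissible curve of length at most $\delta_1$ starting at $x$ ends at a point which is joined to $x'$ by a leafwise path with $1/2\le r\le2$. This proves \eqref{claim}.

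Since $M$ is compact, there is an infinite set $I$ of integers such that the points $x'_n$, $n\in I$, are at mutual distances less than $\delta$. Fix $i\in I$. Then $x_i'\in B(x'_n,\delta)$ for all $n\in I$, so $x'_i$ is contracted by \eqref{claim}. So is $x_i$, which lies in the same leaf.
\end{proof}

\begin{proposition}\label{PropDense}
Every point of $M\setminus\E$ is a limit of contracted points.
\end{proposition}

\begin{proof}
Let $b$ be a frame over such a point, and let $Y$ be the set of viewpoints of its leaf. It is unbounded. If $F$ is not bounded above on $Y$, apply Proposition~\ref{PropKey} with $\xi_n=w_n\exp((m+2)t_ne)$.

Suppose now that $F\le R$ on $Y$, and take $\xi$ with $\ell(\xi)\ge R+1$. The curve $\alpha_\xi$ is short from every point of $Y$. If $y=(w,t)\in Y$ satisfies $\lambda_y(\xi)\ge\eta>0$, then
\[
1+t^2\le t^2+d_N(w,\xi)^2\le C_1t/\eta,
\]
which confines $y$ to a compact subset of $\HH$. Therefore $\inf_{y\in Y}\lambda_y(\xi)=0$, and $\en(b,\alpha_\xi)$ is contracted by Lemma~\ref{LemSlide}. This point tends to $\pi(b)$ as $\ell(\xi)\to\infty$, by Lemmas~\ref{LemHalf} and~\ref{LemShort}.
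\end{proof}

\subsection{Singular metric}
The use of the curvature to produce an invariant singular metric goes back to \cite{FT}, and is central in \cite{Kou,FZ}. We need the following version.

\begin{proposition}\label{PropSing}
Let $V=\bigoplus_{j\ge1}V_j$ be a finite-dimensional $P$-module, where $\delta_t$ acts on $V_j$ by $t^j$. Let $f:B\to V$ be continuous and constant on the leaves of $\hat\F$, with $f(bp)=p^{-1}f(b)$. If $f$ is not identically zero, then $\E\ne\emptyset$.
\end{proposition}

\begin{proof}
Let $j$ be the least index such that the component $f_j$ is not identically zero. Choose a $K_0$-invariant norm on $V_j$. The Lie algebra of $N$ raises degrees, so $|f_j(bp)|=t^{-j}|f_j(b)|$ for $p\in N\delta_tK_0$. The height of $\rho(bp)$ is $t^{-1}$ times that of $\rho(b)$. Consequently
\[
\mu=\frac{|f_j|^{1/j}}{\text{height of }\rho}
\]
descends to a continuous function on $M$. By \eqref{ratio}, every leafwise path satisfies
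\[
\mu(c(0))=\mu(c(1))\,r(c)\le r(c)\max_M\mu.
\]
So the non-empty open set $\{\mu>0\}$ contains no contracted point. By Proposition~\ref{PropDense}, it is contained in $\E$.
\end{proof}

\subsection{Dichotomy}

\begin{proposition}\label{PropClosed}
Either $\E=\emptyset$ or $\E=M$.
\end{proposition}

\begin{proof}
Assume that $\emptyset\ne\E\ne M$. We will find a contracted point in $\E$.

\emph{Step 1: a half-line entering $\E$.} The open set $\pi^{-1}(\E)$ is invariant under $P$ and under flows tangent to $\hat\F$. By regularity, the corresponding vector fields, together with the $Z_v$ for $v\in\g_{-1}$, form a bracket generating family on $B$. If $\pi^{-1}(\E)$ were also invariant under the flows of these $Z_v$, it would be a union of components of $B$, by the Chow--Rashevskii theorem. Then $\E$ would be closed, which is impossible. So an integral curve of some $Z_v$ leaves $\pi^{-1}(\E)$. Stop it at its first exit time and reverse it. We obtain $v\in\g_{-1}$ and an integral curve $\beta:[0,s_0]\to B$ of $Z_v$ such that
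\[
b:=\beta(0)\notin\pi^{-1}(\E),\qquad\beta((0,s_0])\subset\pi^{-1}(\E).
\]
Rescale $v$ so that the vector $e$ given by Lemma~\ref{LemModel}(4) has norm one, and use this $e$ to define $\ell$, $F$ and the half-lines. Write $\xi(u)=\exp(ue)$ and $u_0=1/s_0$. For $u\ge u_0$, the development of $\pi\circ\beta|_{[0,1/u]}$ is $\alpha_{\xi(u)}$. Hence
\begin{equation}\label{inE}
\en(b,\alpha_{\xi(u)})=\pi(\beta(1/u))\in\E.
\end{equation}
Let $\hat L$ be the leaf of $b$. The set $Y=\rho(\hat L)$ is unbounded.

\emph{Step 2: for $u\ge u_0$, the set $Y_u$ of the $y\in Y$ from which $\alpha_{\xi(u)}$ is short is bounded.} Let $b'\in\hat L$, and let $\beta_1$ be the integral curve of $Z_v$ starting at $b'$. For small $s>0$, the flow of $Z_v$ is defined along a path joining $b$ to $b'$ in $\hat L$, so $\beta_1(s)$ lies in the leaf of $\beta(s)$. By Proposition~\ref{PropOpen}(3), this remains true at time $1/u$. Thus $\rho(\beta_1(1/u))$ belongs to a bounded set which does not depend on $b'$. If $\rho(b')\in Y_u$, Lemma~\ref{LemShort} shows that $\rho(b')$ is within distance $1$ of $\exp(v/u)\rho(\beta_1(1/u))$. This proves the assertion.

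\emph{Step 3: the exit points are close to the half-line.} If $F\le R$ on $Y$, then Lemma~\ref{LemHalf} gives $Y=Y_u$ for $u=\max(R,u_0)$, contradicting Step 2. So $b$ has an exit sequence $(\hat c_n,y_n)$. Since $F(y_n)=n$, we have $y_n\notin Y_{u_0}$ for large $n$. Suppose that $d_N(w_n,\xi(u))\ge mt_n$ for all $u\ge u_0$. Then the $y_n$-length of $\alpha_{\xi(u_0)}$ is at most
\[
\int_\R\frac{C_1t_n\,du}{\max(mt_n,|u-\ell(w_n)|)^2}=\frac{4C_1}m=\epsilon,
\]
that is, $y_n\in Y_{u_0}$. Hence, for large $n$, there is $u_n$ with $d_N(w_n,\xi(u_n))<mt_n$. In particular $|u_n-\ell(w_n)|<mt_n$.

Put $\xi_n=\xi(n+2t_n)$. As $n+2t_n=\ell(w_n)+(m+2)t_n$, we get
\[
d_N(w_n,\xi_n)\le(3m+2)t_n.
\]
By Proposition~\ref{PropKey}, infinitely many of the points $\en(b,\alpha_{\xi_n})$ are contracted. By \eqref{inE}, they lie in $\E$ for large $n$. This is a contradiction.
\end{proof}

\subsection{Counter-example in the non-compact case}\label{SectCounter}
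Let $q\ge3$. In the unit ball of $\R^q$, choose open balls $V_n,V'_n$ $(n\ge1)$ with pairwise disjoint closures, shrinking to the origin, such that $V_n'$ is the image of $V_n$ under a similarity $f_n$ of ratio $n$. Give $\R^q$ a metric which is Euclidean on the unit ball and is not conformally flat everywhere.

Remove from $\R^q\times\R$ the spheres $\partial V_n\times\{n\}$ and $\partial V'_n\times\{-n\}$, and cut along the discs $V_n\times\{n\}$ and $V'_n\times\{-n\}$. Using $f_n$, glue the lower side of each of these two discs to the upper side of the other. The result is a connected Hausdorff manifold. The vertical lines induce on it a conformal foliation of codimension $q$, whose transverse conformal structure is not flat.

The holonomy pseudo-group of the transversal $\R^q\times\{0\}$ contains all the $f_n$, and these cannot be isometries of a metric which is continuous at the origin. So the foliation is not Riemannian, and compactness is needed in Theorem~\ref{ThmConf}.

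Every leaf is a closed embedded line, made of at most two vertical pieces. An attractor, in the sense of \cite[Definition 1]{GZ}, is a non-empty closed saturated set contained in the closure of every other leaf of some saturated neighbourhood. Here the minimal sets are the leaves, and none of them is an attractor. This contradicts the assertion of \cite{Zhu11} quoted in the introduction.

\section{Proofs of Theorems \ref{ThmConf}, \ref{ThmMain}, \ref{ThmStab} and Corollary \ref{CorWeyl}}\label{SectProofs}

\subsection{Equicontinuity implies Riemannian}
Results of the following kind are known; see \cite{Tar,Wol} and \cite[Theorem 6.1]{FZ}. We give a direct proof by averaging.

\begin{proposition}\label{PropRiem}
If $\E\ne\emptyset$, then $\F$ is Riemannian. In the conformal case, the invariant metric can be chosen in the conformal class.
\end{proposition}

\begin{proof}
By Proposition~\ref{PropClosed}, $\E=M$. By Proposition~\ref{PropOpen}(2), there are open, saturated, relatively compact sets $S,S'\subset B$ with $B_0\subset S$ and $\bar S\subset S'$. Choose $\eta>0$ as in Proposition~\ref{PropOpen}(1) for $S'$. Decreasing $\eta$, we may assume two more properties. First, the sets $\varphi_a(\bar S)$, $|a|\le\eta$, lie in a compact subset of $S'$. Second, for $b\in S'$, the map $a\mapsto\varphi_a(b)$ sends $\{|a|<\eta\}$ into a foliated chart and induces a diffeomorphism onto an open subset of the local quotient.

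Let $\chi\ge0$ be a smooth function compactly supported in $\{|a|<\eta\}$, with $\chi(0)>0$. Set
\[
\psi(b)=\int_\g\chi(a)\,\mathbf 1_S(\varphi_a(b))\,da\quad(b\in S'),\qquad\psi(b)=0\quad(b\notin S').
\]
This function has compact support in $S'$, is constant on the leaves, and is positive on $B_0$. It is also smooth. Indeed, $\mathbf 1_S$ descends to the local quotient. Taking as variable of integration the projection of $\varphi_a(b)$ to this quotient, we integrate a fixed bounded function against a kernel depending smoothly on $b$.

For $\nu\in\NN_x$ and a frame $b$ over $x$, let $\nu_b\in\g/\p$ be the expression of $\nu$ in this frame. With a left Haar measure on $P$, define
\[
\|\nu\|^2=\int_P\psi(bp)\,|\nu_{bp}|_O^2\,dp.
\]
This does not depend on $b$, and it is a smooth positive definite metric on $\NN$. It is holonomy-invariant because $P$ preserves $\hat\F$, $\psi$ is constant on the leaves, and $h_c$ is the identity in the frames of a lifted path. In the conformal case, each norm $\nu\mapsto|\nu_{bp}|_O$ belongs to the conformal class, and so does $\|\cdot\|$.
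\end{proof}

\subsection{Proof of Theorems \ref{ThmMain} and \ref{ThmConf}}
The curvature is a $P$-equivariant map $\kappa:B\to\Lambda^2(\g/\p)^*\otimes\g$, constant on the leaves. Regularity means that it takes its values in the submodule of degrees at least $1$. If $\kappa\not\equiv0$, then $\E\neq\emptyset$ by Proposition~\ref{PropSing}.

Assume that $\E=\emptyset$. Then $\kappa\equiv0$, so the transverse geometry is locally isomorphic to its model \cite[Proposition 1.5.2]{CS}. The pull-back of $B$ to $\tilde M$ is then
\[
\{(x,g)\in\tilde M\times G:\ g\cdot o=\dev(x)\},\qquad\omega=g^{-1}dg.
\]
The formula $\tilde\rho(x)=g\cdot\rho(x,g)$ defines a $\pi_1(M)$-equivariant map $\tilde\rho:\tilde M\to\HH$. The lifted leaves are the sets $\tilde L\times\{g\}$, where $\tilde L$ is a leaf of $\tilde M$. So every $\tilde\rho(\tilde L)$ is unbounded.

The next argument is of the kind used for closed M\"obius manifolds in \cite{KP}. Suppose that the compact invariant set $K=X\setminus\dev(\tilde M)$ has at least two points. The diameter of $K$ and the distance from $\dev(x)$ to $K$, both measured from $\tilde\rho(x)$, are continuous positive functions of $x$. They descend to $M$, so they are bounded away from zero. Choose points $x_n$ in a leaf $\tilde L$ with $\tilde\rho(x_n)\to\xi\in X$, and apply Lemma~\ref{LemModel}(3). If $\xi\notin K$, the diameter of $K$ tends to $0$. If $\xi\in K$, then the point $\dev(\tilde L)$ differs from $\xi$, and its distance to any point of $K\setminus\{\xi\}$ tends to $0$. Both cases are impossible, so $K$ has at most one point.

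Together with Proposition~\ref{PropRiem}, this proves Theorem~\ref{ThmMain}. Applied to the normal conformal Cartan connection, it proves Theorem~\ref{ThmConf}. \qed

\subsection{Proof of Theorem \ref{ThmStab}}
Case (1) is Proposition~\ref{PropRiem}. Case (2) reduces to it by Proposition~\ref{PropSing}, since all the degrees of $((\g/\p)^*)^{\otimes k}$ are positive.

For (3), assume that $\F$ is not Riemannian, so that $\E=\emptyset$ and $\kappa\equiv0$. Let $L$ be a leaf in which $\Lambda^{-1}\le r(c)\le\Lambda$ for all paths $c$. We must show that $L$ is compact.

Let $b\in B_0$ lie over a point $x\in L$, and let $\hat L$ be its leaf. Normalize $\dev$ so that $b$ lifts to $(\tilde x,1)$. By \eqref{ratio}, the viewpoints $(w,t)$ of $\hat L$ satisfy $\Lambda^{-1}\le t\le\Lambda$. Since $\E=\emptyset$, their coordinate $w$ is unbounded.

Let $\epsilon_1\le\epsilon$ be positive and smaller than the injectivity radius of the visual metrics. There is $R_1$, depending only on $\Lambda$ and $\epsilon_1$, with the following property: if $y=(w,t)$, $t\le\Lambda$ and $d_N(w,\zeta)\ge R_1$, then the $y$-distance from $o$ to $\zeta$ is less than $\epsilon_1$. Indeed, it is the $O$-distance from $o$ to $\delta_t^{-1}(w^{-1}\zeta)$. In this situation, let $\gamma_{y,\zeta}$ be the minimizing geodesic of $|\cdot|_y$ from $o$ to $\zeta$. It is short from $y$, and depends smoothly on $y$.

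Take $\zeta\in N$ with $d_N(1,\zeta)>R_1$, and put $x_\zeta=\en(b,\gamma_{O,\zeta})$. Let $\hat c$ be a path in $\hat L$ starting at $b$, whose viewpoints $y_s=(w_s,t_s)$ satisfy $d_N(w_s,\zeta)\ge R_1$. The path $s\mapsto\en(\hat c(s),\gamma_{y_s,\zeta})$ starts at $x_\zeta$. It lifts to a path in $\dev^{-1}(\zeta)$, so it is leafwise. By Lemma~\ref{LemShort}, the value of $\tilde\rho$ on this lift at time $s$ is within distance $1$ of $y_s$. As in Lemma~\ref{LemSlide}, the ratio of this path is therefore comparable to $\lambda_{y_1}(\zeta)/\lambda_O(\zeta)$, hence to
\begin{equation}\label{twopoints}
\frac{1+d_N(1,\zeta)^2}{1+d_N(w_1,\zeta)^2},
\end{equation}
with constants depending only on $\Lambda$ and $C_1$.

There are two possibilities. If some path from $b$ in $\hat L$ reaches $d_N(w,\zeta)=R_1$, stop it at the first such time. Its ratio then exceeds $\Lambda$, provided $d_N(1,\zeta)$ is larger than a constant $R_0$ independent of $b$. Otherwise all paths from $b$ are allowed, and \eqref{twopoints} takes arbitrarily small values. In both cases, $x_\zeta\notin L$ when $d_N(1,\zeta)>R_0$.

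If $L$ were not compact, some foliated chart would contain two distinct plaques of $L$ arbitrarily close to each other, near a fixed point of the chart. Taking $x$ on the first plaque, the second would contain a point $x_\zeta$ with $\zeta\ne o$ arbitrarily close to $o$. We have just excluded this. \qed

\subsection{Proof of Corollary \ref{CorWeyl}}
Let $\HH$ be the real hyperbolic space of dimension $q+1$, and $G$ its full isometry group. Then $AK_0$ is the linear conformal group of $\R^q$. The stabilizer of $o'$ is the similarity group of $X\setminus\{o'\}\simeq\R^q$, and its Lie algebra is $\g_{-1}\oplus\g_0$. The solder form and the Weyl connection define a $(\g_{-1}\oplus\g_0)$-valued form on the bundle $B'$ of transverse conformal frames. It extends by equivariance to a transverse Cartan connection on $B=B'\times_{AK_0}P$, whose curvature along $B'$ is that of the Weyl connection.

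The subbundle $B'$ is saturated. A leaf of $B'$ is relatively compact as soon as the infinitesimal holonomy is bounded along its projection. So the first assertion follows from Theorem~\ref{ThmStab}(1). The second follows from Theorem~\ref{ThmMain}, since the developing map already omits $o'$. \qed

\section{Conformal product structures}\label{SectProd}

We prove Theorem~\ref{ThmProd}. As $D$ is torsion-free, $T_1$ and $T_2$ are integrable. Let $\F_1$ be the foliation tangent to $T_1$, of codimension $q=\operatorname{rank}T_2\ge3$. Choose a metric $h$ in the conformal class, and write $Dh=-2\theta\otimes h$. For sections $U$ of $T_1$ and $V,W$ of $T_2$,
\[
(\mathcal L_Uh)(V,W)=(D_Uh)(V,W)+h(D_VU,W)+h(V,D_WU)=-2\theta(U)\,h(V,W).
\]
So $h|_{T_2}$ defines a holonomy-invariant transverse conformal structure for $\F_1$, and Theorem~\ref{ThmConf} applies.

Suppose that $\F_1$ is Riemannian. Endow $T_2$ with an invariant transverse metric and $T_1$ with any metric, and declare them orthogonal. This metric on $M$ is complete and bundle-like for $\F_1$, so the integrable distribution $T_2$ is totally geodesic. We use the following theorem of Blumenthal and Hebda \cite{BH}: if a totally geodesic foliation of a complete connected Riemannian manifold has an integrable orthogonal distribution, then the universal cover is diffeomorphic to a product, and the two foliations lift to the foliations by the factors. Thus the structure is global on $\tilde M$.

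If $\F_1$ is not Riemannian, it is transversely M\"obius and its developing map omits at most one point. In that case $\pi_1(M)$ fixes no point of the real hyperbolic space of dimension $q+1$, because the visual metric of a fixed point would pull back to an invariant transverse metric. But every isometric action of a group with property (T) on a real hyperbolic space has a fixed point \cite[Chapter 2]{BHV}. So $\pi_1(M)$ does not have property (T). \qed

\medskip
Some assumption on $\pi_1(M)$ is needed for the last assertion: the flat connection and the coordinate splitting of $(\R^{3}\times\R^3\setminus\{0\})/(x\sim2x)$ form a conformal product structure which is not global on the universal cover.

\end{document}
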